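# Kollár's symplectic invariance conjecture for Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Kähler manifold symplectically deformation equivalent to a Fano manifold, of any dimension, is rationally connected. The result extends to a class of manifolds with nef anticanonical bundle. We also prove that the regularized quantum period of every Fano manifold has nonnegative integer coefficients, and that its A-model conifold value is a positive eigenvalue of quantum multiplication by $c_1$. The last statement settles a conjecture of Galkin, Hu, Iritani, Ke, Li and Su.

## 1. Introduction

All manifolds are connected, complex and of positive dimension. Two compact Kähler manifolds $X,Y$ are *symplectically deformation equivalent* if there is a diffeomorphism $\phi:X\to Y$ such that $\phi^*\omega_Y$ is joined to $\omega_X$ by a path of symplectic forms. Kollár [K2] and Ruan [R] proved that this equivalence preserves uniruledness.

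**Conjecture** (Kollár [K2, 4.2.7]). *It also preserves rational connectedness.*

To my knowledge, the best previous results cover the following rationally connected $X$.

- All threefolds (Tian [T1], after Voisin [V]).
- Fano fourfolds of pseudo-index at least two, and fourfolds with $b_2=2$ (Tian [T2]).
- In arbitrary dimension, the case $b_2=1$, which follows from Kollár–Ruan, and special families. These include homogeneous spaces, certain towers of rational curve and surface fibrations (Tian [T3]), and toric varieties (Tausik [Ta]).

In particular, the Fano case was not settled even in dimension four.

**Theorem A.** *Let $X$ be a Fano manifold. Every compact Kähler manifold symplectically deformation equivalent to $X$ is projective and rationally connected.*

*The same holds if $X$ is a rationally connected projective manifold, $-K_X$ is nef, and the following condition is satisfied.*

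$(*)$ *For every $e$ there is a closed subset $B_e\subset X$ of codimension at least two such that each point outside $B_e$ lies on only finitely many connected reduced curves of degree at most $e$ whose components are all rational and $K_X$-trivial.*

For example, let $-K_X$ be nef and big, and suppose that the anticanonical morphism contracts no divisor to a locus of codimension at least three. Then $X$ is rationally connected [Z], and $(*)$ holds with $B_e$ the union of the fibres of dimension at least two.

For $\beta\in H_2(X,\mathbb Z)$ put $d(\beta)=-K_X\cdot\beta$. When $d(\beta)\ge2$, consider the genus-zero descendant Gromov–Witten invariant
$$p_\beta=\langle\psi^{d(\beta)-2}\,\mathrm{pt}\rangle_\beta .$$
For a Fano manifold, the numbers $d(\beta)!\,p_\beta$ are the coefficients of the *regularized quantum period*.

A morphism $f:\mathbb P^1\to X$ is *free* if it is nonconstant and $f^*T_X$ is globally generated. We then also call the class $f_*[\mathbb P^1]$ free.

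**Theorem B.** *Let $X$ be Fano and $d(\beta)\ge2$. Then $d(\beta)!\,p_\beta$ is a nonnegative integer, and it is positive if and only if $\beta$ is free.*

Mandel [M, Theorem 1.2] proved nonnegativity and integrality when $|-K_X|$ has a smooth member, or a normal crossings member satisfying certain conjectures. Some Fano manifolds have no smooth anticanonical divisor, for instance a product of two del Pezzo surfaces of degree one. Integrality also follows from [To] when $X$ contains a monotone Lagrangian torus. In general it was an empirical observation [CK].

For $\tau\in H^2(X,\mathbb R)$ define
$$\widehat G_\tau(t)=\sum_{k\ge 0} a_kt^k=1+\sum_{d(\beta)\ge2}d(\beta)!\,p_\beta\, e^{\tau\cdot\beta}t^{d(\beta)},\qquad T(\tau)=\limsup_k|a_k|^{1/k}.$$
The number $T(0)$ is the *A-model conifold value* of [GHIKLS].

**Theorem C.** *For every Fano manifold and every $\tau\in H^2(X,\mathbb R)$, the number $T(\tau)$ is a strictly positive eigenvalue of the small quantum multiplication $c_1(X)\star_\tau$. Moreover $T(0)\ge1$.*

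This proves [GHIKLS, Conjecture 1.3]. That paper establishes the conjecture when $X$ has a suitable Laurent polynomial mirror with nonnegative coefficients, or satisfies Property $\mathcal O$ and Gamma conjecture I. Theorem C also gives the positivity anticipated in [LKH], and proves the conjecture mentioned in [JK] that $c_1\star$ always has a nonzero eigenvalue.

**Method and credit.** Following Ruan, Lin [L] proves the symplectic invariance of nefness of $K$ for Kähler threefolds. He finds non-splitting families of rational curves, shows that they give nonzero Gromov–Witten invariants, and transports these to the other manifold. We follow that scheme but allow the curves to split. The class $\psi$ defines a contraction of the moduli space, and the unwanted split curves have an image too small to contribute.

For Fano manifolds, the underlying dimension count is due to Mandel [M, Lemma 2.2], and the inequality $p_\beta\geq 0$ is implicit there. The contraction comes from Givental's map to the space of quasimaps. Comparing Gromov–Witten classes with the maximal rationally connected fibration goes back to Voisin [V].

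The main new step is to show that the classes with $p_\beta\neq0$ span $H_2(X,\mathbb Q)$. This forces rational connectedness without any invariant having two point insertions. The extension in §5 and the integrality argument in §6 are also new. Kollár's conjecture for arbitrary rationally connected manifolds is not settled here.

## 2. Standard facts

Fix an embedding $X\subset\mathbb P^N$ of a projective $n$-fold. "Degree" refers to this embedding.

### Rational curves

**(R1)** For every $e$, some proper closed subset $Z_e\subset X$ contains the image of every nonconstant, nonfree morphism $\mathbb P^1\to X$ of degree at most $e$ [K1, II.3.10–3.11].

**(R2)** A free class $\gamma$ has $d(\gamma)\ge2$. The free morphisms of class $\gamma$ form a smooth scheme of pure dimension $d(\gamma)+n$, and evaluation at $\infty$ is smooth on it. A general member of each component avoids any given closed subset of codimension at least two [K1, II.3.5, II.3.7].

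**(R3)** A comb with a fixed handle $\mathbb P^1\to X$ and sufficiently many free teeth has a smoothable subcomb containing the handle and at least one tooth [K1, II.7.9].

**(R4)** Fano manifolds are rationally connected [C2, KMM]. If $X$ is rationally connected, then $h^{2,0}(X)=0$ and any two points lie on a rational curve [K1, IV.3]. Moreover, the classes of rational curves span $H_2(X,\mathbb Q)$ [TZ].

**(R5)** A compact Kähler manifold $Y$ has a maximal rationally connected fibration $Y\dashrightarrow R$. It restricts to a proper holomorphic map between dense Zariski open sets. A very general fibre $F$ is smooth, projective and rationally connected (possibly a point), and it contains every rational curve that meets it. If $Y$ is projective, $R$ can be taken projective. See [C1, C2, C3] and [K1, IV.5].

Write $\operatorname{Hom}_\gamma(x)$ for the scheme of morphisms $\mathbb P^1\to X$ of class $\gamma$ sending $\infty$ to $x$. By (R1) and (R2), we can fix a very general point $x\in X$ with the following properties.

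1. The point $x$ lies in no $Z_e$.
2. For $\gamma\ne0$, the scheme $\operatorname{Hom}_\gamma(x)$ is nonempty exactly when $\gamma$ is free. It is then smooth of pure dimension $d(\gamma)$.
3. If $(*)$ is assumed, then for every free $\gamma$ and every $e$, the members of $\operatorname{Hom}_\gamma(x)$ that meet $B_e$ form a set of dimension less than $d(\gamma)$.

The scheme $\operatorname{Hom}_0(x)$ is a point, so it has dimension $d(0)$.

### Gromov–Witten invariants

**(G1)** Let $M_\beta$ be the fibre over $x$ of the evaluation map $\overline M_{0,1}(X,\beta)\to X$. It is a proper Deligne–Mumford stack with a perfect obstruction theory of virtual dimension $d(\beta)-2$, and
$$p_\beta=\int_{[M_\beta]^{\rm vir}}\psi^{d(\beta)-2}.$$
Here $\psi=c_1(\mathbb L)$, where $\mathbb L$ is the cotangent line at the marked point. On an open substack whose dimension equals the virtual dimension, the virtual class is the ordinary fundamental cycle [B, BF].

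**(G2)** Genus-zero invariants are defined for closed symplectic manifolds, are invariant under symplectic deformation, and agree with the algebraic ones on projective manifolds [FO, R, S]. If $Y$ is Kähler and $p_\beta(Y)\neq0$, then every point of $Y$ lies on the image of a genus-zero stable map of class $\beta$.

**(G3)** Let $\{\phi_i\}$ and $\{\phi^i\}$ be dual bases of even cohomology, and let $D\in H^2$. Since $D\cup\mathrm{pt}=0$, the divisor equation and the topological recursion relation give, for $\beta\ne0$,
$$
(D\cdot\beta)\langle\psi^a\mathrm{pt},\alpha\rangle_\beta=
\begin{cases}
\langle\mathrm{pt},D,\alpha\rangle_\beta,&a=0,\\[3pt]
\displaystyle\sum_{\substack{\beta_1+\beta_2=\beta\\ \beta_1\neq0}}\sum_i
\langle\psi^{a-1}\mathrm{pt},\phi_i\rangle_{\beta_1}\langle\phi^i,D,\alpha\rangle_{\beta_2},&a\ge1.
\end{cases}
$$
The string equation gives $p_\beta=\langle\psi^{d(\beta)-1}\mathrm{pt},1\rangle_\beta$. In particular, the $p_\beta$ are determined by the primary three-point invariants.

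## 3. The contraction defined by $\psi$

Fix a class $\beta$ of degree $e>0$ with $d=d(\beta)\ge2$, and write $M=M_\beta$. Choose coordinates on $\mathbb P^N$ in which $x=[1:0:\dots:0]$.

### Framed maps

For $(C,\sigma,f)\in M$, let $C_0$ be the component containing the marked point $\sigma$. A *framing* is an isomorphism $(C_0,\sigma)\cong(\mathbb P^1,\infty)$. Equivalently, it is an element $t$ such that $1,t$ is a basis of $H^0(C,\mathcal O(\sigma))$.

In families, these spaces form a rank-two vector bundle that is an extension of $\mathbb L^{-1}$ by $\mathcal O$. Framed maps therefore form a torsor $\widehat M\to M$ under the affine group $\{t\mapsto at+b\}$.

A framed map has a *main map* $f_0=f|_{C_0}\in\operatorname{Hom}_\gamma(x)$, which may be constant. The rest of $C$ consists of trees attached at distinct points $t_1,\dots,t_k\in\mathbb A^1$. By stability, their degrees $e_1,\dots,e_k$ are positive.

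Let $Q$ be the affine space of tuples of polynomials $(P_0,\dots,P_N)$ with $P_0$ monic of degree $e$ and $\deg P_i<e$ for $i>0$. The affine group acts on $Q$ by
$$P(t)\mapsto a^eP((t-b)/a).$$
Under the subgroup $\mathbb G_m$, the coefficient of $t^{e-j}$ has weight $j$. Thus $Q$ is a vector space with positive weights and origin $o=(t^e,0,\dots,0)$.

Let $Q_0\subset Q$ be the hyperplane on which the coefficient of $t^{e-1}$ in $P_0$ vanishes. Translation gives a $\mathbb G_m$-equivariant isomorphism $Q\cong\mathbb A^1\times Q_0$, where $\mathbb A^1$ has weight one. Let
$$\mathbf P=(Q_0\setminus\{o\})/\mathbb G_m$$
be the associated weighted projective variety. It carries the ample $\mathbb Q$-divisor class $h=c_1(\mathcal O(m))/m$, for $m$ sufficiently divisible.

Write $f_0=[F_0:\dots:F_N]$, where the $F_i$ have no common factor and $F_0$ is monic. Define
$$q(C,\sigma,f,t)=(F_0,\dots,F_N)\cdot\prod_{j=1}^k(t-t_j)^{e_j}\in Q. \tag{1}$$
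This point determines $f_0$ and the divisor $\sum e_j[t_j]$, and is determined by them. Nilpotents do not affect Chow groups, so it suffices to construct morphisms on the reduced stacks.

**Lemma 3.1.** *Formula (1) defines an equivariant morphism $q:\widehat M\to Q$. It induces a morphism $g:M\to\mathbf P$ with $g^*h=\psi$.*

*Proof.* The pair $(f,t)$ is an unpointed stable map to $\mathbb P^N\times\mathbb P^1$ of bidegree $(e,1)$. Givental's morphism
$$\overline M_{0,0}(\mathbb P^N\times\mathbb P^1,(e,1))\to\mathbb P\big(H^0(\mathbb P^1,\mathcal O(e))^{N+1}\big)$$
replaces each tree by a base point whose multiplicity is the degree of the tree ([G]; [LLY, Lemma 2.6]). This gives $q$, and equivariance is clear from (1).

The substack $q^{-1}(Q_0)$ is isomorphic to the quotient of $\widehat M$ by translations, which is the frame bundle of $\mathbb L^{-1}$. A coordinate of weight $j$ on $Q_0$ therefore gives a section of $\mathbb L^j$.

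These sections have no common zero. Indeed, if $q=o$, then $f_0$ is constant and there is exactly one tree, so $C_0$ is unstable. The sections define $g$, and $g^*\mathcal O(m)=\mathbb L^m$. ∎

Put $\Sigma=g(M)$, a closed subset of $\mathbf P$, and set
$$\widehat\Sigma=\widehat\Sigma_\beta=q(\widehat M)\cup\{\text{translates of }o\}.$$
This is the product of $\mathbb A^1$ with the affine cone over $\Sigma$. It is closed in $Q$, and has dimension $\dim\Sigma+2$ when $M$ is nonempty.

### The dimension count

For the rest of this section, assume that $-K_X$ is nef.

Call the tree at $t_j$ *pinned* if $f_0(t_j)\in Z_e$, and *loose* otherwise. Let $\ell$ be the number of loose trees. A loose tree has a nonconstant component through $f_0(t_j)$. That component is free, so it has anticanonical degree at least two. Hence
$$d(\gamma)+2\ell\le d. \tag{2}$$

Since $f_0(\infty)=x\notin Z_e$, the set $f_0^{-1}(Z_e)$ is finite. Once $f_0$ is given, the pinned trees thus have finitely many possible attaching points.

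There are finitely many choices of the discrete data, namely $\gamma$, the $e_j$, and which trees are loose. For each choice, the corresponding points of $Q$ form a constructible set of dimension at most
$$d(\gamma)+\ell. \tag{3}$$

**Lemma 3.2.** *We have $\dim\widehat\Sigma\le d$. Let $\mathcal E$ be a constructible set of main maps with $\dim\mathcal E<d$. Outside a closed subset of dimension less than $d$, every point of $\widehat\Sigma$ lies in $q(\widehat M)$ and satisfies $d(\gamma)=d$ and $f_0\notin\mathcal E$. For every framed map over such a point, all components of all trees are $K_X$-trivial.*

*Proof.* The translates of $o$ form a line, and $d\ge2$. If $d(\gamma)<d$, then (2) gives
$$d(\gamma)+\ell\le\frac{d(\gamma)+d}{2}<d.$$
If $d(\gamma)=d$, all trees are pinned and all their components are $K_X$-trivial. Each such $f_0$ then gives only finitely many points of $Q$. These points therefore form a set of dimension at most $d$, and those with $f_0\in\mathcal E$ form a set of dimension less than $d$. ∎

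**Proposition 3.3.** *Suppose that $q$ has finite fibres outside a closed subset of $\widehat\Sigma$ of dimension less than $d$. Let $\Sigma_i$ be the irreducible components of $\Sigma$ of dimension $d-2$. Then*
$$p_\beta=\sum_i m_i\,(h^{d-2}\cdot\Sigma_i)\qquad\text{with all } m_i>0. \tag{4}$$
*In particular $p_\beta\ge0$, with strict inequality exactly when $\dim\widehat\Sigma=d$.*

*Proof.* Since $\dim\Sigma\le d-2$, the classes $[\Sigma_i]$ form a basis of $A_{d-2}(\Sigma)_{\mathbb Q}$. Write
$$g_*[M]^{\rm vir}=\sum_i m_i[\Sigma_i].$$
Lemma 3.1 and the projection formula give the equality in (4).

By the hypothesis and semicontinuity of fibre dimension, $g$ has finite fibres over some nonempty open set $U_i\subset\Sigma$ contained in $\Sigma_i$. The open substack $g^{-1}(U_i)$ has dimension $d-2$ and surjects onto $U_i$. By (G1), the virtual class restricts to its fundamental cycle, so $m_i>0$. Finally, $h^{d-2}\cdot\Sigma_i>0$ because $h$ is ample. ∎

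**Corollary 3.4.** *If $X$ is Fano, then $p_\beta\ge0$, and $p_\beta>0$ exactly when $\beta$ is free. The $d$-dimensional components of $\widehat\Sigma$ are the closures of the images of the components of $\operatorname{Hom}_\beta(x)$.*

*Proof.* A Fano manifold has no $K_X$-trivial curves. By Lemma 3.2, outside a subset of $\widehat\Sigma$ of dimension less than $d$, only maps without trees occur. These form the open subscheme $\operatorname{Hom}_\beta(x)\subset\widehat M$, on which $q$ is injective. This scheme has pure dimension $d$ if $\beta$ is free, and is empty otherwise. Now apply Proposition 3.3. ∎

## 4. Proof of Theorem A for Fano manifolds

For a compact Kähler manifold $Y$, define
$$V(Y)=\operatorname{span}_{\mathbb Q}\{\beta: d(\beta)\geq 2,\ p_\beta(Y)\ne0\}\subset H_2(Y,\mathbb Q).$$
By (G2), symplectic deformation equivalences preserve this subspace.

**Proposition 4.1.** *If $V(Y)=H_2(Y,\mathbb Q)$, then $Y$ is projective and rationally connected.*

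*Proof.* Let $F$ be a very general fibre as in (R5), and choose $y\in F$. If $p_\beta(Y)\neq0$, then (G2) gives a genus-zero stable map of class $\beta$ through $y$. Its image is a connected union of rational curves, so it lies in $F$.

Hence $H_2(F,\mathbb Q)\to H_2(Y,\mathbb Q)$ is surjective, and the restriction map
$$H^2(Y,\mathbb C)\to H^2(F,\mathbb C)$$
is injective. Since $h^{2,0}(F)=0$, we get $h^{2,0}(Y)=0$. By Kodaira's theorem, $Y$ is projective.

Let $Y^\circ\to R^\circ$ be the proper part of the fibration, and suppose that $\dim R>0$. Choose a prime divisor in $R^\circ$ that misses the image of $F$. The closure of its preimage is a nonzero effective divisor on $Y$ disjoint from $F$. Its cohomology class is nonzero but restricts to zero on $F$, a contradiction. Thus $R$ is a point and $Y=F$. ∎

**Lemma 4.2.** *If $X$ is a rationally connected projective manifold, the free classes span $H_2(X,\mathbb Q)$.*

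*Proof.* This is the usual comb argument. By (R4), it suffices to treat the class of a rational curve $\Gamma$. Join many distinct points of $\Gamma$ to $x$ by rational curves $C_i$. These curves are free by the choice of $x$.

Use them as the teeth of a comb whose handle is the normalization of $\Gamma$. By (R3), a subcomb of class
$$\beta=[\Gamma]+\sum_{i\in I}[C_i],\qquad I\neq\emptyset,$$
is smoothable. The subcomb passes through $x$, so a general member of the smoothing is not contained in $Z_{\deg\beta}$. That member is therefore free. Thus $[\Gamma]=\beta-\sum_{i\in I}[C_i]$ lies in the span of the free classes. ∎

Now let $X$ be Fano. Corollary 3.4 and Lemma 4.2 give $V(X)=H_2(X,\mathbb Q)$. The same equality holds for every $Y$ symplectically deformation equivalent to $X$, and Proposition 4.1 applies. This proves the first assertion of Theorem A. ∎

## 5. Proof of Theorem A under condition $(*)$

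Assume that $-K_X$ is nef and $(*)$ holds, and write $V=V(X)$. Split curves can now contribute to $p_\beta$. We show that their contributions are positive in a minimal class outside $V$.

Call $\beta$ *full* if it has positive degree, $d(\beta)\ge2$, and $\dim\widehat\Sigma_\beta=d(\beta)$. Free classes are full, because $q$ is injective on $\operatorname{Hom}_\beta(x)$. By §4, the following proposition completes the proof of Theorem A.

**Proposition 5.1.** *Every full class lies in $V$.*

*Proof.* Suppose not, and choose a full class $\beta\notin V$ of least degree $e$. Put $d=d(\beta)$.

Let $\mathcal E_1$ be the set of main maps of all framed stable maps whose class $\beta'$ satisfies
$$d(\beta')=d,\qquad \deg\beta'<e,\qquad\beta'\notin V.$$
Only finitely many such classes are represented by stable maps, and none of them is full. Since a point of $Q$ determines its main map, $\dim\mathcal E_1<d$.

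Let $\mathcal E_2$ be the set of main maps of degree at most $e$ and anticanonical degree $d$ that meet $B_e$. By the choice of $x$, we also have $\dim\mathcal E_2<d$.

Apply Lemma 3.2 with $\mathcal E=\mathcal E_1\cup\mathcal E_2$, and let $w\in\widehat\Sigma_\beta$ lie outside the resulting exceptional set. We claim that $q^{-1}(w)$ is finite.

The point $w$ determines $f_0$ and the attaching points of the trees. If there are no trees, the fibre is a single point. Otherwise, consider any framed map over $w$. The class $\gamma$ of $f_0$ has $d(\gamma)=d$ and degree less than $e$. Since $f_0\notin\mathcal E_1$, it follows that $\gamma\in V$. Some tree therefore has a component whose image is a curve with class outside $V$. Let $t_j$ be the attaching point of this tree, and put $\Gamma_0=\{f_0(t_j)\}$.

Among the images of the nonconstant components of this tree, choose a shortest sequence $\Gamma_1,\dots,\Gamma_s$ such that
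$$\Gamma_{i-1}\cap\Gamma_i\ne\emptyset\quad(1\le i\le s),\qquad[\Gamma_s]\notin V.$$
By minimality, these curves are distinct, $[\Gamma_i]\in V$ for $1\le i<s$, and
$$\Gamma_i\cap\Gamma_{i'}=\emptyset\qquad\text{for }0\le i,i'\le s\text{ with }|i-i'|\ge2. \tag{5}$$

Attach the normalizations of $\Gamma_1,\dots,\Gamma_s$ to $f_0$ as a chain starting at $t_j$. By (5), the two nodes on each intermediate component are distinct. We obtain a framed stable map with main map $f_0$ and class
$$\beta'=\gamma+\sum_{i=1}^s[\Gamma_i].$$
This class satisfies $\beta'\notin V$, $d(\beta')=d$ and $\deg\beta'\le e$. Since $f_0\notin\mathcal E_1$, we must have $\deg\beta'=e$.

Consequently the original map has just one tree. That tree has exactly $s$ nonconstant components, and they map birationally onto $\Gamma_1,\dots,\Gamma_s$.

The tree has no contracted component. Indeed, by stability, a maximal connected contracted subcurve would meet at least three other components of $C$. Its image would then lie on three of $\Gamma_0,\dots,\Gamma_s$, contradicting (5).

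Since $f_0(t_j)\notin B_e$, condition $(*)$ leaves finitely many choices for $\Gamma_1\cup\dots\cup\Gamma_s$. Distinct irreducible curves meet in finitely many points, so there are also finitely many choices for the nodes. This proves the claim.

Proposition 3.3 now gives $p_\beta>0$, which contradicts $\beta\notin V$. ∎

## 6. Integrality: proof of Theorem B

For a graded module $L$, write $H_L(u)=\sum_j(\dim L_j)u^j$. We need an elementary bound on the poles of this series.

**Lemma 6.1.** *Let $S$ be a polynomial ring whose variables have positive integer weights, and let $L\ne0$ be a finitely generated graded $S$-module. At a primitive $m$-th root of unity, the pole order of $H_L$ is at most the dimension of the fixed locus $(\operatorname{Supp}L)^{\mu_m}$.*

*Proof.* We use induction on $\dim L$. A graded prime filtration reduces the statement to $L=S/\mathfrak p$. If $\dim L=0$, there is no pole. Otherwise, for any variable $y\notin\mathfrak p$ of weight $a$,
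$$(1-u^a)H_L(u)=H_{L/yL}(u).$$

Suppose that some such $y$ has $m\nmid a$. Then $1-u^a$ does not vanish at the given root, and the induction hypothesis for $L/yL$ gives the bound.

Otherwise $\mu_m$ fixes $\operatorname{Supp}L$ pointwise. The pole order of $H_{L/yL}$ is at most $\dim L-1$, and division by $1-u^a$ increases it by at most one. ∎

Let $X$ be Fano, and keep the notation of §3. By Corollary 3.4, it remains to prove that $d!\,p_\beta\in\mathbb Z$ when $\beta$ is free.

**Step 1: the multiplicities in (4) equal one.** Suppose that $f\in\operatorname{Hom}_\beta(x)$ has an automorphism of order $r\ge2$ fixing $\infty$. Then $f(t)=\bar f((t-b)^r)$ for some $b$. The map $\bar f$ passes through $x$, so it is free and $d/r\ge2$. Such maps $f$ form a set of dimension at most $d/r+1<d$.

A general member of each component of $\operatorname{Hom}_\beta(x)$ therefore has no nontrivial automorphism. The stack $M$ is smooth at that member, which is the only point of its fibre under $g$. Hence $m_i=1$.

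**Step 2: a Hilbert series formula.** Let $R_i$ be the graded coordinate ring of the cone over $\Sigma_i$, and put
$$W_i=\mathbb A^1\times\operatorname{Spec}R_i\subset\widehat\Sigma.$$
By Step 1, $\mathbb G_m$ acts generically freely on $\operatorname{Spec}R_i$. Thus the degrees occurring in the domain $R_i$ have greatest common divisor one.

For $j\to\infty$ through sufficiently divisible integers,
$$\dim(R_i)_j\sim(h^{d-2}\cdot\Sigma_i)\frac{j^{d-2}}{(d-2)!}.$$
Multiplication by nonzero homogeneous elements is injective, so the same asymptotic holds in every residue class. Writing $H_i$ for the Hilbert series of $\mathbb C[W_i]$, we obtain
$$\lim_{u\to1}(1-u)^dH_i(u)=h^{d-2}\cdot\Sigma_i. \tag{6}$$

**Step 3: $\dim W_i^{\mu_m}\le\lfloor d/m\rfloor$ for all $m$.** This is clear for $m=1$, so let $m\ge2$. We bound the larger set $\widehat\Sigma^{\mu_m}$. The only fixed translate of $o$ is $o$ itself.

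At a fixed point of $q(\widehat M)$, both $f_0$ and the divisor $\sum e_j[t_j]$ are invariant under $\mu_m$. Hence
$$f_0(t)=\bar f(t^m),\qquad\bar f\in\operatorname{Hom}_{\bar\gamma}(x),\qquad m\bar\gamma=\gamma.$$
The maps $\bar f$ depend on $d(\gamma)/m$ parameters.

The nonzero attaching points form orbits of size $m$. Whether a tree is loose depends only on $f_0(t_j)$, so this property is constant on each orbit. The loose attaching points therefore contribute at most $\ell/m$ parameters, and the pinned ones contribute none. By (2), the dimension is at most $(d(\gamma)+\ell)/m\le d/m$.

**Step 4: conclusion.** The rational function $H_i$ has its finite poles at roots of unity. At a primitive $m$-th root of unity, the polynomial $\prod_{a=1}^d(1-u^a)$ vanishes to order $\lfloor d/m\rfloor$. By Step 3 and Lemma 6.1,
$$H_i(u)\prod_{a=1}^d(1-u^a)$$
is a polynomial. It has integer coefficients because the series $H_i$ does. By (6), its value at $u=1$ is $d!\,(h^{d-2}\cdot\Sigma_i)$, which is therefore a positive integer. Summing over $i$ in (4) proves Theorem B. ∎

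As a check, take $X=\mathbb P^n$ and curves of degree $e$. Then $\widehat\Sigma=Q$ has the weights $1,\dots,e$, each repeated $n+1$ times. Formula (6) gives the known value $p_\beta=(e!)^{-(n+1)}$.

## 7. The conifold value: proof of Theorem C

As in [GHIKLS], the eigenvalue statement follows from nonnegativity of the coefficients and the quantum differential equation. We include the argument.

Let $U=c_1(X)\star_\tau$ act on $H^{\rm ev}(X,\mathbb C)$, and let $\nu$ act on $H^{2j}$ as multiplication by $n-j$. Put $v_0=\mathrm{pt}$ and
$$v_k=\sum_{\beta\ne0}\sum_i e^{\tau\cdot\beta}\langle\psi^{k-1}\mathrm{pt},\phi_i\rangle_\beta\,\phi^i\qquad(k\ge1).$$

By the dimension axiom, the $H^{2j}$-component of $v_k$ involves only classes with $d(\beta)=k+n-j$. The sums are finite because $X$ is Fano. Applying (G3) with $D=c_1(X)$ gives
$$(k+1+\nu)v_{k+1}=Uv_k.$$
It follows that the series $w(t)=\sum_k k!\,v_kt^k$ converges near zero and satisfies
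$$(1-tU)\,t\,w'(t)=(tU-\nu)\,w(t). \tag{7}$$
By the string equation, $\int_Xw(t)=\widehat G_\tau(t)$. In particular $T(\tau)<\infty$.

Choose a free class $\beta_0$. All its positive multiples are free, so Theorem B gives
$$a_{m\,d(\beta_0)}\ge e^{m\,\tau\cdot\beta_0}\qquad(m\ge1).$$
Hence $T(\tau)\ge e^{\tau\cdot\beta_0/d(\beta_0)}>0$, and $T(0)\ge1$.

The series $\widehat G_\tau$ has nonnegative coefficients and finite radius of convergence $\rho=1/T(\tau)$. By Pringsheim's theorem, it does not extend holomorphically to a neighbourhood of $\rho$.

Suppose that $T(\tau)$ is not an eigenvalue of $U$. Then (7) is nonsingular on a small disc $\Delta$ centred at $\rho$. The equation has only finitely many singular points, so $w$ can be continued from a small nonzero $t$ into $\Delta$ along a path inside $\{|t|<\rho\}$. Along this path, $\int_Xw$ continues to equal $\widehat G_\tau$.

Since (7) is linear and nonsingular on $\Delta$, the continued solution extends to all of $\Delta$. This extends $\widehat G_\tau$ across $\rho$, a contradiction. ∎
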